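\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,url}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{ThmIntro}{Theorem}
\newtheorem{CorIntro}[ThmIntro]{Corollary}
\newtheorem{PropIntro}[ThmIntro]{Proposition}
\theoremstyle{definition}
\newtheorem{DefnIntro}[ThmIntro]{Definition}
\newtheorem{RemIntro}[ThmIntro]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}

\title[Integrable measure equivalence rigidity]{Integrable measure equivalence rigidity for polycyclic groups of higher rank}
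\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the theorem of Ornstein and Weiss, all infinite amenable groups are measure equivalent. We prove that for a class of polycyclic groups, a first moment condition on the cocycles restores the rigidity known for higher rank lattices. For instance, let $\Gamma$ be the upper triangular subgroup of $\SL_n(\mathcal{O}_K)$, where $n\ge 3$ and $K\neq\Q$ is a totally real number field. Then every finitely generated group that is integrably measure equivalent to $\Gamma$ is virtually a lattice in the same solvable Lie group as $\Gamma$. For mixing actions of lattices in this Lie group, integrable orbit equivalence implies conjugacy. The exponent is optimal: for every $p<1$, the group $\Gamma$ is $L^p$ measure equivalent to a lamplighter group. The proof starts from the mean ergodic theorem for cocycles of Cornulier and Tessera.
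\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $\Gamma$ and $\Lambda$ be finitely generated groups. A {\it coupling} of $\Gamma$ and $\Lambda$ is a standard Borel space $\Omega$ with a nonzero $\sigma$-finite measure, commuting measure-preserving actions of $\Gamma$ and $\Lambda$, and Borel subsets $X,Y$ of finite measure such that $\Omega=\bigsqcup_{\lambda\in\Lambda}\lambda X=\bigsqcup_{\gamma\in\Gamma}\gamma Y$. Each $\omega\in\Omega$ determines maps $f_\omega:\Gamma\to\Lambda$ and $f'_\omega:\Lambda\to\Gamma$, by
\[\gamma^{-1}\omega\in f_\omega(\gamma)X,\qquad \lambda^{-1}\omega\in f'_\omega(\lambda)Y.\]
The coupling is $L^p$ if $\int_X|f_\omega(\gamma)|^p\,d\omega$ and $\int_Y|f'_\omega(\lambda)|^p\,d\omega$ are finite for all $\gamma$ and $\lambda$, where $|\cdot|$ is a word length. The groups are then called $L^p$ {\it measure equivalent}. For $p=1$ we speak of {\it integrable} couplings and integrable measure equivalence \cite{BFS}.

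With no integrability condition, all infinite amenable groups are measure equivalent \cite{OW}. At the other extreme, Shalom \cite{Shalom} observed that quasi-isometric amenable groups have a coupling with bounded cocycles, and he used it to transfer reduced cohomology. Cornulier and Tessera \cite{CT} extended the underlying vanishing theorem, due to Delorme, to weakly almost periodic Banach modules. Since these include $L^1$ of a probability space, they obtained a mean ergodic theorem for integrable cocycles of many solvable groups. This leads one to ask how much of a solvable group is remembered by an integrable coupling.

For groups of polynomial growth the answer is known. Growth is an invariant by a result of Bowen, and so is the associated Carnot group by a result of Austin \cite{Austin}. Delabie, Llosa Isenrich and Tessera \cite{DLT} proved that there is no further invariant. In exponential growth, the known examples point to flexibility. Delabie, Koivisto, Le Ma\^itre and Tessera \cite{DKLT} showed that the solvable Baumslag--Solitar group $\mathrm{BS}(1,k)$ and the lamplighter group $(\Z/k\Z)\wr\Z$ are $L^p$ measure equivalent for every finite $p$.

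The situation is very different for non-amenable groups. Furman \cite{F1,F2} proved that a group measure equivalent to a lattice in a simple Lie group of higher rank is, up to finite groups, a lattice in the same Lie group. Bader, Furman and Sauer \cite{BFS} proved the analogue for integrable couplings of lattices in $\mathrm{SO}(n,1)$. Our purpose is to prove a theorem of this type for some polycyclic groups. To our knowledge, none was known for an amenable group of exponential growth.

\subsection{Main results}

\begin{DefnIntro}\label{defR}
Let $\mathfrak{S}$ be the class of Lie groups $G=N\rtimes A$, where $N\neq 1$ is a simply connected nilpotent Lie group, $A$ is a real vector group, and
\begin{enumerate}
\item\label{r1} the Lie algebra of $N$ is a direct sum $\n=\bigoplus\n_\alpha$ of nonzero subspaces, $t\in A$ acts on $\n_\alpha$ by the scalar $e^{\alpha(t)}$, and the {\it weights} $\alpha\in A^*$ are nonzero and span $A^*$.
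\end{enumerate}
Let $\mathfrak{R}\subset\mathfrak{S}$ be the class of those groups for which, in addition,
\begin{enumerate}\setcounter{enumi}{1}
\item\label{r2} each $\n_\alpha$ is a line, and no two distinct weights are positively proportional;
\item\label{r3} the center of $\n$ is contained in $[\n,\n]$.
\end{enumerate}
\end{DefnIntro}

Lattices in these groups are cocompact, polycyclic and of exponential growth. The following groups are virtually lattices in groups of the class $\mathfrak{R}$ (Proposition \ref{examples}). Here $K\neq\Q$ is any totally real number field.
\begin{itemize}
\item The upper triangular subgroup of $\SL_n(\mathcal{O}_K)$, for $n\ge3$. For $\SL_3(\Z[\sqrt2])$ it has Hirsch length 8.
\item More generally $\mathbb{B}(\mathcal{O}_K)$, where $\mathbb{B}$ is the standard Borel subgroup of a semisimple Chevalley group with no factor of rank one.
\end{itemize}

Our main result is the following.

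\begin{ThmIntro}\label{Main}
Let $\Gamma$ be a lattice in a group $G$ of the class $\mathfrak{R}$. A finitely generated group $\Lambda$ is integrably measure equivalent to $\Gamma$ if and only if some finite index subgroup of $\Lambda$ is isomorphic to a lattice in $G$.
\end{ThmIntro}

It is deduced from a description of the couplings of $\Gamma$ with itself. View $A$ as a subgroup of $\Aut(N)$, let $W$ be its normalizer, and put $\hG=N\rtimes W$. This is a group of affine transformations of $N$, and $G$ is normal in it.

\begin{ThmIntro}\label{taut}
Let $\Gamma$ be a lattice in a group $G$ of the class $\mathfrak{R}$, and let $\Omega$ be an integrable coupling of $\Gamma$ with itself. There is a measurable map $\omega\mapsto\phi_\omega$ from $\Omega$ to $\hG$ such that
\[\phi_{(\gamma,\gamma')\omega}=\gamma'\phi_\omega\gamma^{-1}\]
for all $(\gamma,\gamma')\in\Gamma\times\Gamma$ and almost every $\omega$.
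\end{ThmIntro}

Amenability is invariant under quasi-isometry, so Shalom's observation turns Theorem \ref{Main} into a geometric statement.

\begin{CorIntro}\label{qi}
Every finitely generated group quasi-isometric to a lattice in a group $G$ of the class $\mathfrak{R}$ is virtually a lattice in $G$.
\end{CorIntro}

Quasi-isometric rigidity of polycyclic groups goes back to Eskin, Fisher and Whyte \cite{EFW} and Peng \cite{Peng}. The recent preprint \cite{OAI} proves that a group quasi-isometric to any polycyclic group is virtually polycyclic, with a possibly different ambient Lie group. We do not use these results. The maps $f_\omega$ of an integrable coupling are in general far from being quasi-isometries.

The first half of our argument applies to the whole class $\mathfrak{S}$, where it gives an invariant.

\begin{ThmIntro}\label{rays}
Let $\Gamma$ and $\Gamma'$ be lattices in groups $N\rtimes A$ and $N'\rtimes A'$ of the class $\mathfrak{S}$. If they are integrably measure equivalent, then some linear isomorphism $A\to A'$ induces a bijection between the two sets of half-lines spanned by the weights.
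\end{ThmIntro}

\subsection{Orbit equivalence and conjugacy}
Consider free measure-preserving actions of $\Gamma$ and $\Lambda$ on a standard probability space, with the same orbits. The orbit relation is a coupling, with the diagonal as a common fundamental domain. The actions are {\it integrably orbit equivalent} if this coupling is integrable.

For ergodic actions of $\Z$, integrable orbit equivalence implies conjugacy up to an automorphism of $\Z$. This is Belinskaya's theorem \cite{Bel}. It fails for $\Z^2$, since every free ergodic action of $\Z^2$ is boundedly orbit equivalent to a mixing one \cite{FF}. For our groups, rigidity reappears.

\begin{ThmIntro}\label{oe}
Let $\Gamma$ be a lattice in a group of the class $\mathfrak{R}$. Suppose that a free mixing action of $\Gamma$ is integrably orbit equivalent to a free action of a finitely generated group $\Lambda$. Then the two actions are conjugate, through an isomorphism $\Lambda\to\Gamma$.
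\end{ThmIntro}

\subsection{Optimality of the exponent}
Theorem \ref{Main} fails for every exponent below 1.

\begin{PropIntro}\label{sharp}
Every polycyclic group of exponential growth is $L^p$ measure equivalent to $(\Z/2\Z)\wr\Z$, for all $0<p<1$.
\end{PropIntro}

\begin{RemIntro}
We do not classify all polycyclic groups up to integrable measure equivalence. Condition (\ref{r3}) excludes the case where $N$ is abelian, and in particular the group $\mathrm{SOL}$. For these groups we only obtain Theorem \ref{rays}. Condition (\ref{r2}) excludes number fields with a complex place.
\end{RemIntro}

\subsection{Outline of the proof}
The ergodic theorem of \cite{CT} shows that $f_\omega$ is asymptotically linear in the direction of $A$. It follows that the image of almost every coset $nA$ stays close, in probability, to a unique coset $\phi_\omega(n)A$. This is a ray approximation in the style of Kaimanovich \cite{Kai}. The strong F\o lner sets of \cite{CT} show that $f_\omega$ cannot bring divergent rays together. Hence $\phi_\omega$ permutes the foliations of $N$ defined by the weights, without collapsing any of them. The commutation relations then force $\phi_\omega$ to be affine. Such relations between Lyapunov foliations are a familiar tool in higher rank dynamics; see for instance \cite{EK}.

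The passage from Theorem \ref{taut} to Theorems \ref{Main} and \ref{oe} is Furman's method \cite{F1,F2}, in the form given in \cite{BFS}. We include the short argument. Proposition \ref{sharp} is proved by a random variant of the F\o lner tilings of \cite{DKLT}.

\section{Preliminaries on the classes $\mathfrak{S}$ and $\mathfrak{R}$}

\subsection{Notation and known results}
Let $G=N\rtimes A$ be in the class $\mathfrak{S}$, and let $h:G\to A$ be the projection. Inside $G$ we write $A$ multiplicatively, so that $t^m$ stands for $mt$. We call $t\in A$ {\it regular} if no weight vanishes at $t$. The group $N$ is both the derived subgroup and the nilradical of $G$. Every lattice in $G$ is cocompact and polycyclic, and meets $N$ in a cocompact lattice \cite[Chapter III]{Rag}. If $G$ has a lattice, it is unimodular.

Fix a left-invariant Riemannian distance $d$ on $G$, and write $|g|=d(1,g)$. On a lattice, $d$ is quasi-isometric to the word metric. Fix also a norm on $\n$, and write $\|n\|=\|\log n\|$ for $n\in N$. Up to multiplicative constants,
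\begin{equation}\label{metric}
1+|na|\asymp 1+\|a\|+\log(1+\|n\|)\qquad(n\in N,\ a\in A).
\end{equation}
Let us recall why. The $N$-component of a product of $r$ bounded elements is a product of $r$ elements of norm $e^{O(r)}$, so it has norm $e^{O(r)}$. Conversely, $n$ is a product of $\dim N$ exponentials of weight vectors, of size polynomial in $\|n\|$. Since the weights are nonzero, each factor is conjugated into a bounded set by an element of $A$ of logarithmic size.

For $t\in A$, let $N_t$ be the subgroup with Lie algebra $\bigoplus_{\alpha(t)\ge0}\n_\alpha$. From (\ref{metric}) we get:

\begin{lem}\label{diverge}
If $p\in N_t$, then $(t^{-m}pt^m)_{m\ge0}$ is bounded. If $p\in N\smallsetminus N_t$, then $\liminf_{m\to+\infty}|t^{-m}pt^m|/m>0$.\qed
\end{lem}

The group $G$ is real triangulable, so it belongs to the class $\mathfrak{C}$ of \cite{CT}. We use two results of that paper, with the numbering of its arXiv version.

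\begin{thm}[{\cite[Corollary 21]{CT}}]\label{ergodic}
Let $G$ act ergodically on a probability space $Z$, preserving the measure, and let $b:G\to L^1(Z)$ be a continuous 1-cocycle. Then $\|b(g)-\int b(g)\|_1=o(|g|)$ as $|g|\to\infty$.
\end{thm}

\begin{thm}[{\cite[Theorem 6.10]{CT}}]\label{folner}
Suppose that $G$ is unimodular, and let $B(r)$ be the closed ball of radius $r$ centered at $1$. There are a constant $C$ and, for each integer $r\ge1$, a compact set $F_r\subset B(Cr)$ of positive measure such that $\vol(B(r)F_r)\le C\,\vol(F_r)$.
\end{thm}

In \cite{CT} the ball is written on the right. Unimodularity allows us to take inverses.

\subsection{Approximation by lines}

\begin{lem}\label{track}
Let $(g_m)_{m\in\Z}$ be a sequence in $G$ such that $d(g_m,g_{m+1})=o(|m|)$ and $h(g_m)/m\to\tau$ as $|m|\to\infty$. Then there is $\xi\in N$ such that $d(g_m,\xi\tau^m)=o(|m|)$. If $\tau$ is regular, $\xi$ is unique.
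\end{lem}

\begin{proof}
If $\xi$ and $\xi'$ both work, then $\xi^{-1}\xi'\in N_\tau\cap N_{\tau^{-1}}$ by Lemma \ref{diverge}. This group is trivial when $\tau$ is regular.

For the existence, we may move $g_m$ by $o(|m|)$ and assume that $g_m=n_m\tau^m$ with $n_m\in N$. Call a sequence in $N$ {\it tempered} if its norm is at most $e^{o(|m|)}$. Since the group law is polynomial, tempered sequences form a group. By (\ref{metric}), it suffices to prove the following: if $(\tau^{-m}n_m^{-1}n_{m+1}\tau^m)$ is tempered, then so is $(\tau^{-m}\xi^{-1}n_m\tau^m)$ for some $\xi$. This only involves $N$ and a diagonal automorphism, and we prove it by induction on $\dim N$.

Choose a central $A$-invariant one-parameter subgroup, identify it with $\R$, and let $\beta$ be its weight. Apply the induction hypothesis to the quotient. After a left translation we can write $n_m=z_m\tau^me_m\tau^{-m}$, with $z_m\in\R$ and $(e_m)$ tempered. Then
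\[\tau^{-m}n_m^{-1}n_{m+1}\tau^m=\big(e^{-m\beta(\tau)}(z_{m+1}-z_m)\big)\cdot e_m^{-1}\,\tau e_{m+1}\tau^{-1},\]
so that $|z_{m+1}-z_m|\le e^{m\beta(\tau)+o(|m|)}$. Let $\xi=\lim_{m\to+\infty}z_m$ if $\beta(\tau)<0$, let $\xi=\lim_{m\to-\infty}z_m$ if $\beta(\tau)>0$, and let $\xi=z_0$ if $\beta(\tau)=0$. In each case, summing the differences gives $|z_m-\xi|\le e^{m\beta(\tau)+o(|m|)}$ as $m\to\pm\infty$, as required.
\end{proof}

\subsection{The group $\hG$}\label{sec:hat}
Assume that $G$ is in the class $\mathfrak{R}$. The group $W$ permutes the lines $\n_\alpha$. The automorphisms of $\n$ acting by a positive scalar on each of these lines form a vector group. It contains $A$ and has finite index in $W$. In particular, every compact subgroup of $\hG/G=W/A$ is finite.

\begin{lem}\label{icc}
Let $\Gamma$ be a lattice in $G$. The only probability measure on $\hG$ that is invariant under conjugation by $\Gamma$ is the Dirac mass at $1$.
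\end{lem}

\begin{proof}
Averaging over $G/\Gamma$ does not change the mass of $\{1\}$. So we may assume that the measure is invariant under conjugation by $G$. Write an element of $\hG$ as $\psi=n\theta$, with $n\in N$ and $\theta\in W$. For $p\in N$, the $N$-component of $p^m\psi p^{-m}$ is $p^mn\,\theta(p)^{-m}$. In exponential coordinates this is a polynomial in $m$. By Poincar\'e recurrence it is constant, for almost every $\psi$.

Letting $p$ range over a countable dense set, we see that almost every $\psi$ centralizes $N$. Then $\theta$ is inner, hence unipotent. Some power of $\theta$ is diagonal, so $\theta=1$ and $\psi\in N$. Finally, if $t$ is regular, $1$ is the only point of $N$ that is recurrent under conjugation by $t$.
\end{proof}

\subsection{Examples in the class $\mathfrak{R}$}

\begin{prop}\label{examples}
Let $K$ be a totally real number field of degree $k\ge2$. Let $\mathbb{B}=\mathbb{U}\rtimes\mathbb{T}$ be the standard Borel subgroup of a semisimple Chevalley group with no factor of rank one. Then a finite index subgroup of $\mathbb{B}(\mathcal{O}_K)$ is a lattice in a group of the class $\mathfrak{R}$.
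\end{prop}

\begin{proof}
Let $\mathfrak{t}$ be the Lie algebra of $\mathbb{T}(\R)$, and put
\[N=\mathbb{U}(\R)^k,\qquad A=\{(t_1,\dots,t_k)\in\mathfrak{t}^k:t_1+\dots+t_k=0\}.\]
The real embeddings of $K$ make $\mathbb{U}(\mathcal{O}_K)$ a lattice in $N$. By Dirichlet's unit theorem, the logarithms of the totally positive elements of $\mathbb{T}(\mathcal{O}_K)$ form a lattice in $A$. This gives the required lattice in $N\rtimes A$.

The weights are the forms $\alpha(t_i)$, for $\alpha$ a positive root. They are nonzero and span $A^*$. Suppose that $\alpha(t_i)=c\beta(t_j)$ on $A$, with $c>0$. If $i\ne j$, taking $t_j=-t_i$ gives $\alpha=-c\beta$, which is impossible for positive roots. So $i=j$, and $\alpha=\beta$ because the root system is reduced. This proves (\ref{r2}). The center of $\n$ is spanned by the highest root spaces of the simple factors. In rank at least two these lie in $[\n,\n]$.
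\end{proof}

\section{Couplings and boundary maps}

\subsection{Elementary properties of couplings}\label{sec:comp}
In a coupling of $\Gamma$ and $\Lambda$ we have
\begin{equation}\label{equiv}
f_{\gamma\lambda\omega}(\gamma g)=\lambda f_\omega(g).
\end{equation}
So $\omega\mapsto|f_\omega(g)^{-1}f_\omega(gs)|$ is $\Lambda$-invariant, and its integral over $X$ does not depend on $g$. For an integrable coupling, the triangle inequality then gives
\begin{equation}\label{linear}
\int_X|f_\omega(\gamma)|\,d\omega\le C|\gamma|,\qquad \int_Y|f'_\omega(\lambda)|\,d\omega\le C|\lambda|.
\end{equation}

Let $\Omega_1$ be a coupling of $\Gamma$ and $\Delta$, and $\Omega_2$ a coupling of $\Delta$ and $\Lambda$. Their {\it composition} is the quotient of $\Omega_1\times\Omega_2$ by the diagonal action of $\Delta$. It is a coupling of $\Gamma$ and $\Lambda$, with fundamental domains $X_1\times X_2$ and $Y_1\times Y_2$. Its maps are $f_{\omega_2}\circ f_{\omega_1}$ and $f'_{\omega_1}\circ f'_{\omega_2}$. By (\ref{linear}) and Fubini's theorem, a composition of integrable couplings is integrable.

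\subsection{Induction to the Lie group}
For the rest of this section, $\Omega$ is an integrable coupling of lattices $\Gamma\subset G=N\rtimes A$ and $\Gamma'\subset G'=N'\rtimes A'$, where $G,G'$ are in the class $\mathfrak{S}$.

Choose a bounded Borel set $D$ with $G=\bigsqcup_\gamma\gamma D$, and extend $f_\omega$ to $G$ by giving it the value $f_\omega(\gamma)$ on $\gamma D$. We take $1\in D$. Extend $f'_\omega$ to $G'$ in the same way. Formula (\ref{equiv}) still holds for $g\in G$.

Put $\Y=\Omega\times G$, and write $f(y)=f_\omega(g)$ for $y=(\omega,g)$. The group $\Gamma\times\Gamma'$ acts on $\Y$ by $(\gamma,\gamma')(\omega,g)=(\gamma\gamma'\omega,\gamma g)$, with fundamental domain $X\times D$. Let $Z$ be the quotient, normalized to be a probability space. We regard invariant functions on $\Y$ as functions on $Z$.

The right action $(\omega,g)s=(\omega,gs)$ of $G$ preserves the measure of $\Y$, and it descends to $Z$. It is ergodic on $Z$ if $\Omega$ is {\it ergodic}, that is, ergodic under $\Gamma\times\Gamma'$. The formula
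\[c(y,s)=f(y)^{-1}f(ys)\]
defines a cocycle $Z\times G\to G'$. For $y=(\omega,g)\in X\times D$, it equals $f_\omega(\gamma)$ when $gs\in\gamma D$. As $s$ ranges over a compact set, only finitely many $\gamma$ occur. So $|c(\cdot,s)|$ is bounded in $L^1(Z)$ on compact sets of $s$, and $s\mapsto h(c(\cdot,s))$ is a continuous 1-cocycle with values in $L^1(Z,A')$.

\subsection{A lower bound in probability}
The next lemma is where the integrability of the inverse maps $f'_\omega$ is used.

\begin{lem}\label{lower}
Let $s_m,s'_m\in G$ satisfy $\liminf d(s_m,s'_m)/m>0$. Then there is no subset of $Z$ of positive measure on which $d(f(ys_m),f(ys'_m))/m$ tends to $0$ in probability.
\end{lem}

\begin{proof}
Apply Theorem \ref{folner} to $G'$, and put $F'_r=B(r)F_r$. Define a function on $Z$ by
\[u_r(\omega,g)=\frac1{\vol(F_r)}\int_{F'_r}d\big(g,f'_\omega(f_\omega(g)s)\big)\,ds.\]
Suppose that $d(f_\omega(g_1),f_\omega(g_2))\le r$. Then $f_\omega(g_2)F_r$ is contained in both $f_\omega(g_1)F'_r$ and $f_\omega(g_2)F'_r$. Averaging the inequality $d(g_1,g_2)\le d(g_1,f'_\omega(x))+d(g_2,f'_\omega(x))$ over $x\in f_\omega(g_2)F_r$, we obtain
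\begin{equation}\label{pair}
d(g_1,g_2)\le u_r(\omega,g_1)+u_r(\omega,g_2).
\end{equation}

We claim that the family $(u_r/r)$ is bounded in probability. On $X\times D$ we have $f_\omega(g)=1$, and hence $u_r\le C\big(d(g,f'_\omega(1))+v_r(\omega)\big)$. Here $v_r(\omega)$ is the average of $d(f'_\omega(1),f'_\omega(s))$ over $s\in F'_r$. The function $v_r$ is $\Gamma$-invariant, and $\int_Yv_r=O(r)$ by (\ref{linear}). Finitely many $\Gamma$-translates of $Y$ cover $X$ up to an arbitrarily small measure. So the claim follows from Markov's inequality.

Choose $\delta>0$ such that $d(s_m,s'_m)\ge\delta m$ for large $m$. Let $\eps>0$ and $r=\lceil\eps m\rceil$. By (\ref{pair}) and the invariance of the measure, for large $m$ we have
\[\mathbf{P}\big(d(f(ys_m),f(ys'_m))\le\eps m\big)\le2\,\mathbf{P}(u_r\ge\delta m/2).\]
By the claim, the upper limit of the right-hand side as $m\to\infty$ tends to $0$ with $\eps$. The lemma follows.
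\end{proof}

\subsection{The linear part}

\begin{prop}\label{drift}
Suppose that $\Omega$ is ergodic. There is a linear isomorphism $L:A\to A'$ with the following property. For all $t\in A$ and $s\in G$, and for almost every $y$, we have, as $|m|\to\infty$,
\[\frac1m\,h(f(yt^m))\to Lt,\qquad d\big(f(yt^m),f(yt^ms)\big)=o(|m|).\]
\end{prop}

\begin{proof}
The distance above is $|c(yt^m,s)|$. It is $o(|m|)$ almost everywhere, by integrability and the Borel--Cantelli lemma.

The map $s\mapsto\int_Zh(c(\cdot,s))$ is a continuous homomorphism $G\to A'$. It is trivial on $N=[G,G]$, so it has the form $L\circ h$ with $L$ linear. By Birkhoff's theorem, $h(c(y,t^m))/m$ converges almost everywhere as $m\to+\infty$, and also as $m\to-\infty$. By Theorem \ref{ergodic}, both limits equal $Lt$.

Suppose that $Lt=0$. Lemma \ref{track}, applied with $\tau=0$, gives $d(f(y),f(yt^m))=o(m)$ almost everywhere. By Lemma \ref{lower} this forces $t=0$. So $L$ is injective. Exchanging the two groups gives $\dim A'\le\dim A$, so $L$ is bijective.
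\end{proof}

\subsection{The boundary map}\label{sec:xi}
Fix $t_0\in A$. Consider the Borel set of those $y\in\Y$ for which the sequence $(f(yt_0^m))_{m\in\Z}$ satisfies the hypotheses of Lemma \ref{track} with a regular $\tau$. On this set the lemma defines a point $\xi(y)\in N'$. The map $\xi$ has a Borel graph, so it is Borel. Its definition does not involve the measure on $\Omega$. If $G'$ acts on $N'=G'/A'$, uniqueness gives
\begin{equation}\label{xieq}
\xi((\gamma,\gamma')y)=\gamma'\cdot\xi(y).
\end{equation}
For $p\in N$, put
\[\kappa(y,p)=\xi(y)^{-1}\xi(yp)\in N'.\]
Then $\kappa(y,pq)=\kappa(y,p)\kappa(yp,q)$. Replacing $y$ with $(\gamma,\gamma')y$ conjugates $\kappa(y,p)$ by $h(\gamma')$.

\begin{prop}\label{boundary}
Suppose that $\Omega$ is ergodic and that $Lt_0$ is regular. Then $\xi$ is defined almost everywhere, and:
\begin{enumerate}
\item\label{b1} there is a measurable map $(\omega,n)\mapsto\phi_\omega(n)$ such that $\xi(\omega,na)=\phi_\omega(n)$ almost everywhere;
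\item\label{b2} for all $p\in N$ and $t\in A$, and for almost every $y$, we have $\kappa(y,p)\in N'_{Lt}$ if and only if $p\in N_t$.
\end{enumerate}
\end{prop}

\begin{proof}
Proposition \ref{drift}, with $t=s=t_0$, shows that $\xi$ is defined almost everywhere. With $t=t_0$ and $s=a\in A$, it shows that $\xi(ya)=\xi(y)$ almost everywhere, because $a$ commutes with $t_0$. Fubini's theorem gives (\ref{b1}).

For (\ref{b2}), put $\bar f(y)=\xi(y)\,h(f(y))\in G'$. By (\ref{xieq}), $\bar f$ has the same equivariance as $f$. So $d(f,\bar f)$ is a finite measurable function on $Z$. Consider the following functions on $Z$:
\[\Delta_m(y)=d\big(f(yt^m),f(ypt^m)\big),\qquad\bar\Delta_m(y)=d\big(\bar f(yt^m),\bar f(ypt^m)\big).\]
Since $G$ preserves the measure, $(\Delta_m-\bar\Delta_m)/m\to0$ in probability.

By (\ref{b1}) and Proposition \ref{drift}, for almost every $y$ the point $\bar f(yt^m)$ lies at distance $o(m)$ from $\xi(y)(Lt)^m$. The same holds with $yp$ in place of $y$. Hence, almost everywhere,
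\[\bar\Delta_m(y)=\big|(Lt)^{-m}\kappa(y,p)(Lt)^m\big|+o(m).\]
Let $E\subset Z$ be the set where $\kappa(y,p)\in N'_{Lt}$. It is well defined because $A'$ normalizes $N'_{Lt}$. By Lemma \ref{diverge}, $\bar\Delta_m/m$ tends to $0$ almost everywhere on $E$, and has a positive lower limit almost everywhere off $E$.

If $p\in N_t$, then $\Delta_m(y)=|c(yt^m,t^{-m}pt^m)|$ is bounded in $L^1(Z)$. So $\bar\Delta_m/m\to0$ in probability, and $E$ is conull. If $p\notin N_t$, then $d(t^m,pt^m)$ grows linearly. As $\Delta_m/m\to0$ in probability on $E$, Lemma \ref{lower} shows that $E$ is null.
\end{proof}

\begin{cor}\label{roots}
Under the same assumptions, let $p\in N\smallsetminus\{1\}$. Then $\kappa(y,p)\ne1$ for almost every $y$. If moreover $p\in\exp\n_\alpha$, then $\log\kappa(y,p)$ almost surely lies in the sum of those $\n'_\beta$ for which $\beta\circ L$ is a positive multiple of $\alpha$.
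\end{cor}

\begin{proof}
Since the weights are nonzero, $p\notin N_t$ for some $t$. This gives the first statement. For the second, apply Proposition \ref{boundary}(\ref{b2}) to a countable dense set of $t$ in the half-space $\{\alpha>0\}$. If $\log\kappa(y,p)$ has a nonzero component in $\n'_\beta$, then the nonzero linear form $\beta\circ L$ is nonnegative on this half-space. It is therefore a positive multiple of $\alpha$.
\end{proof}

\subsection{Proof of Theorem \ref{rays}}\label{sec:rays}
The ergodic decomposition of the action of $\Gamma$ on $\Omega/\Gamma'\simeq X$ writes the measure of $\Omega$ as an integral of ergodic invariant measures. By Fubini's theorem, almost all of them define integrable couplings. So we may assume that $\Omega$ is ergodic.

Choose $t_0$ such that $Lt_0$ is regular. By Corollary \ref{roots}, every half-line spanned by a weight of $G$ is the pullback under $L$ of a half-line spanned by a weight of $G'$. By symmetry, the two finite sets of half-lines have the same cardinality. So $L$ induces a bijection between them.\qed

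\medskip

In particular, for an ergodic coupling, $Lt_0$ is regular whenever $t_0$ is.

\section{Rigidity of the boundary map}

In this section $G=G'$ is in the class $\mathfrak{R}$, and $\Omega$ is an integrable coupling of $\Gamma$ with itself. We fix a regular element $t_0$, and define $\xi$ and $\kappa$ as in \S\ref{sec:xi}. Until \S\ref{sec:taut} we assume that $\Omega$ is ergodic.

Write $U_\alpha=\exp\n_\alpha$. By Theorem \ref{rays} and Condition (\ref{r2}), there is a permutation $\sigma$ of the weights such that $\sigma\alpha\circ L$ is a positive multiple of $\alpha$. Corollary \ref{roots} becomes
\begin{equation}\label{perm}
\kappa(y,p)\in U_{\sigma\alpha}\smallsetminus\{1\}\quad\text{for almost every $y$, whenever }p\in U_\alpha\smallsetminus\{1\}.
\end{equation}
We say that a measurable function $\psi$ on $\Y$ is {\it invariant} under a subgroup $H\subset N$ if, for each $q\in H$, we have $\psi(yq)=\psi(y)$ almost everywhere.

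\subsection{Commutation relations}

\begin{lem}\label{commut}
Let $\alpha\ne\beta$ be weights, let $p\in U_\alpha$ and $q\in U_\beta$, and put $w=p^{-1}q^{-1}pq$. Write $P=\kappa(y,p)$ and $Q=\kappa(y,q)$. Then, for almost every $y$,
\[\kappa(yq,p)=P,\qquad\kappa(yp,q)=Q,\qquad\kappa(yqp,w)=P^{-1}Q^{-1}PQ.\]
\end{lem}

\begin{proof}
Suppose first that $\alpha$ and $\beta$ are linearly independent. Let $M$ be the subgroup corresponding to the weights in the open cone $\R_{>0}\alpha+\R_{>0}\beta$. Define $M'$ in the same way from $\sigma\alpha$ and $\sigma\beta$. Then $w\in M$. The group $M$ is generated by the subgroups $U_\delta$ that it contains, and $\sigma$ maps the weights of $M$ to weights of $M'$. By (\ref{perm}) and the cocycle identity, $\kappa(\cdot,w)$ takes its values in $M'$.

Otherwise $\beta$ is a negative multiple of $\alpha$. Then $\alpha+\beta$ is not a weight, by (\ref{r1}) and (\ref{r2}), so $U_\alpha$ and $U_\beta$ commute. The same holds for $U_{\sigma\alpha}$ and $U_{\sigma\beta}$. In this case $w=1$, and we put $M'=1$.

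In both cases $U_{\sigma\alpha}U_{\sigma\beta}M'$ is a group in which $M'$ is normal, with quotient the direct product $U_{\sigma\alpha}\times U_{\sigma\beta}$. The relation $pq=qpw$ gives
\[\kappa(y,p)\,\kappa(yp,q)=\kappa(y,q)\,\kappa(yq,p)\,\kappa(yqp,w).\]
Projecting to the quotient and using (\ref{perm}), we get the first two equalities. The third follows from them.
\end{proof}

\begin{prop}\label{constant}
For every $p\in N$, the function $\kappa(\cdot,p)$ is $N$-invariant.
\end{prop}

\begin{proof}
Let $N_0$ be the set of those $p$ for which this holds. By the cocycle identity, $N_0$ is a subgroup. So it suffices to show that it contains each $U_\alpha$. Let $p\in U_\alpha\smallsetminus\{1\}$. By Lemma \ref{commut}, $\kappa(\cdot,p)$ is invariant under $U_\beta$ for every $\beta\neq\alpha$.

Suppose that $\n_\alpha\subset[\n,\n]$. Then the groups $U_\beta$, for $\beta\ne\alpha$, generate $N$ modulo $[N,N]$. As $N$ is nilpotent, they generate $N$, and so $p\in N_0$. The ideal $[\n,\n]$ is a sum of weight lines, so we have shown that $[N,N]\subset N_0$.

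Suppose now that $\n_\alpha\not\subset[\n,\n]$. By Condition (\ref{r3}), there is a weight $\beta$ with $[\n_\alpha,\n_\beta]\ne0$. As seen in the proof of Lemma \ref{commut}, $\alpha$ and $\beta$ are then linearly independent, and hence so are $\sigma\alpha$ and $\sigma\beta$. Take $q\in U_\beta\smallsetminus\{1\}$. Then $w=p^{-1}q^{-1}pq$ is a nontrivial element of $[N,N]$. So $\kappa(\cdot,w)$ is $N$-invariant, and it is almost everywhere nontrivial by Corollary \ref{roots}.

Choose nonzero vectors $E\in\n_{\sigma\alpha}$ and $F\in\n_{\sigma\beta}$, and write
\[\kappa(y,p)=\exp(a(y)E),\qquad\kappa(y,q)=\exp(b(y)F).\]
By Lemma \ref{commut}, the commutator of these two elements is $\kappa(y,w)\ne1$. Hence $[E,F]\ne0$. By the Baker--Campbell--Hausdorff formula, the component of weight $\sigma\alpha+\sigma\beta$ of $\log\kappa(y,w)$ is $a(y)b(y)[E,F]$. So the product $ab$ is $N$-invariant.

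The function $b$ is $U_\alpha$-invariant by Lemma \ref{commut}, and it is almost everywhere nonzero by (\ref{perm}). Therefore $a$ is $U_\alpha$-invariant. Thus $\kappa(\cdot,p)$ is invariant under all the groups $U_\delta$, and $p\in N_0$.
\end{proof}

\subsection{The boundary map is affine}

\begin{prop}\label{affine}
For almost every $\omega$, the map $\phi_\omega:N\to N$ agrees almost everywhere with an element of $\hG$.
\end{prop}

\begin{proof}
For $y=(\omega,na)$ we have $\kappa(y,p)=\phi_\omega(n)^{-1}\phi_\omega(n\,apa^{-1})$. Apply Proposition \ref{constant} and Fubini's theorem. For almost every $\omega$ there is a measurable map $\theta_\omega:N\to N$ such that
\[\phi_\omega(np)=\phi_\omega(n)\theta_\omega(p)\quad\text{for almost every }(n,p).\]
Then $\theta_\omega(pq)=\theta_\omega(p)\theta_\omega(q)$ for almost every $(p,q)$. So $\theta_\omega$ agrees almost everywhere with a continuous endomorphism \cite[Appendix B]{Zim}, which we still call $\theta_\omega$. It follows that $\phi_\omega$ agrees almost everywhere with $n\mapsto n_\omega\theta_\omega(n)$, for some $n_\omega\in N$. In particular, for each $p$ we have almost everywhere
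\begin{equation}\label{kappatheta}
\kappa((\omega,na),p)=\theta_\omega(apa^{-1}).
\end{equation}
By (\ref{perm}), $\theta_\omega(U_\alpha)=U_{\sigma\alpha}$ for all $\alpha$. So $\theta_\omega$ is an automorphism.

It remains to see that $\theta_\omega$ normalizes $A$. Fix $p\in U_\alpha\smallsetminus\{1\}$, and put
\[\chi(y)=\log\|\kappa(y,p)\|-(\sigma\alpha)\big(h(f(y))\big).\]
Under $(\gamma,\gamma')$, both terms of the difference increase by $(\sigma\alpha)(h(\gamma'))$. So $\chi$ is a function on $Z$, and $(\chi(yt^m)-\chi(y))/m$ tends to $0$ in probability for every $t\in A$. On the other hand, by (\ref{kappatheta}) and Proposition \ref{drift}, it tends almost everywhere to $\alpha(t)-(\sigma\alpha)(Lt)$. Hence $\sigma\alpha\circ L=\alpha$ for all $\alpha$. This says that $\theta_\omega t\theta_\omega^{-1}=Lt$ in $\Aut(N)$, for all $t\in A$.
\end{proof}

\subsection{Proof of Theorem \ref{taut}}\label{sec:taut}
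We no longer assume that $\Omega$ is ergodic. Recall that the Borel map $\xi$ was defined independently of the measure on $\Omega$. Let $\Omega_0$ be the set of those $\omega$ for which there is $\phi_\omega\in\hG$ such that $\xi(\omega,na)$ is defined and equal to $\phi_\omega(n)$ for almost every $na\in G$.

The element $\phi_\omega$ is unique. Moreover, $\hG$ injects continuously into the Polish space of classes of measurable maps $G\to N$. So $\Omega_0$ is a Borel set and $\omega\mapsto\phi_\omega$ is a Borel map. By \S\ref{sec:rays} and Proposition \ref{affine}, $\Omega_0$ is conull for almost every ergodic component of the measure. Hence it is conull. Finally, (\ref{xieq}) says that $\phi_{(\gamma,\gamma')\omega}\circ\gamma=\gamma'\circ\phi_\omega$ as transformations of $N$.\qed

\section{Proof of Theorems \ref{Main} and \ref{oe}}

Throughout this section, $\Gamma$ is a lattice in a group $G$ of the class $\mathfrak{R}$.

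\subsection{Construction of a homomorphism}

\begin{prop}\label{hom}
Let $\Sigma$ be an integrable coupling of $\Gamma$ with a finitely generated group $\Lambda$. There are a homomorphism $\rho:\Lambda\to\hG$ and a measurable map $\Psi:\Sigma\to\hG$ such that, almost everywhere,
\[\Psi(\gamma\lambda x)=\gamma\,\Psi(x)\,\rho(\lambda)^{-1}\qquad(\gamma\in\Gamma,\ \lambda\in\Lambda).\]
The kernel of $\rho$ is finite and its image is discrete. The subgroup $\rho(\Lambda)\cap G$ has finite index in $\rho(\Lambda)$ and is a lattice in $G$.
\end{prop}

\begin{proof}
Let $X$ and $Y$ be the fundamental domains of $\Lambda$ and $\Gamma$ in $\Sigma$, and let $\mu$ be the measure. By \S\ref{sec:comp}, $(\Sigma\times\Sigma)/\Lambda$ is an integrable coupling of $\Gamma$ with itself. Theorem \ref{taut}, followed by inversion, gives a measurable map $\Phi:\Sigma^2\to\hG$ with
\[\Phi(\gamma_1\lambda x,\gamma_2\lambda y)=\gamma_1\Phi(x,y)\gamma_2^{-1}.\]

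Consider the map $(x,y,z)\mapsto\Phi(x,y)\Phi(z,y)^{-1}\Phi(x,z)^{-1}$ on $\Sigma^3$. It is invariant under the diagonal action of $\Lambda$, and under the actions of $\Gamma$ on $y$ and on $z$. The quotient of $\Sigma^3$ by these three actions is identified with $X\times Y\times Y$, so it has finite measure. The action of $\Gamma$ on $x$ preserves this measure and conjugates the values of the map. By Lemma \ref{icc}, the map equals $1$ almost everywhere.

Choose a typical $y_0$ and put $\Psi(x)=\Phi(x,y_0)$. Then $\Psi(\gamma x)=\gamma\Psi(x)$ and $\Phi(x,z)=\Psi(x)\Psi(z)^{-1}$ almost everywhere. Since $\Phi$ is $\Lambda$-invariant, $\Psi(\lambda x)^{-1}\Psi(x)$ is almost everywhere equal to a constant $\rho(\lambda)$. This defines the homomorphism $\rho$.

If $K\subset\hG$ is compact, then
\[\mu(\Psi^{-1}(K))\le\mu(Y)\cdot\#(\Gamma\cap KK^{-1})<\infty,\]
because each $\Gamma$-orbit meets $\Psi^{-1}(K)$ in at most $\#(\Gamma\cap KK^{-1})$ points. Choose $K$ such that $X_0=X\cap\Psi^{-1}(K)$ has positive measure, and let $K'\subset\hG$ be compact. The sets $\lambda X_0$, for $\rho(\lambda)\in K'$, are disjoint and contained in $\Psi^{-1}(KK'^{-1})$. So there are finitely many of them. Thus $\rho$ has finite kernel and discrete image.

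The map $\Psi$ pushes the finite measure of $\Sigma/\Gamma$ to a measure on the group $\hG/G$ that is invariant under right translation by the image of $\Lambda$. This image is therefore relatively compact, and so it is finite by \S\ref{sec:hat}. Hence $\Lambda_0=\rho^{-1}(G)$ has finite index in $\Lambda$.

Likewise, the finite measure of $\Sigma/\Lambda_0$ gives a finite $\Gamma$-invariant measure on $\hG/\rho(\Lambda_0)$. Averaging over $G/\Gamma$ makes it $G$-invariant. Disintegrate it over $\hG/G$, on which $G$ acts trivially. We find a fiber $\psi G/\rho(\Lambda_0)$ carrying a finite nonzero $G$-invariant measure. Since $\psi$ normalizes $G$, it follows that $\rho(\Lambda_0)$ is a lattice in $G$.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}
Suppose that $\Lambda$ is integrably measure equivalent to $\Gamma$. By Proposition \ref{hom}, a finite index subgroup $\Lambda_0$ maps onto a lattice in $G$ with finite kernel. Being finite-by-polycyclic, $\Lambda_0$ is virtually polycyclic, and hence residually finite. So some finite index subgroup of $\Lambda_0$ meets the kernel trivially. It is isomorphic to a lattice in $G$.

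Conversely, $G$ is a coupling of any two of its lattices, and a group is a coupling of itself with any finite index subgroup. Bounded fundamental domains make these couplings integrable, and we compose them.\qed

\subsection{Proof of Theorem \ref{oe}}
Let $\Sigma$ be the coupling given by the orbit relation. Its two fundamental domains have measure 1, and the given actions are those of $\Gamma$ on $\Sigma/\Lambda$ and of $\Lambda$ on $\Sigma/\Gamma$. Proposition \ref{hom} provides a $\Gamma$-equivariant map
\[\pi:\Sigma/\Lambda\to\hG/\rho(\Lambda).\]

We show that $\pi$ is almost everywhere constant. Choose $\gamma\ne1$ in $\Gamma\cap N$. It has infinite order, so it is a mixing transformation of $\Sigma/\Lambda$. The group $\rho(\Lambda)$ meets $N$ in a cocompact lattice. Hence $N\rho(\Lambda)$ is closed in $\hG$, and the $N$-orbits in $\hG/\rho(\Lambda)$ are compact nilmanifolds. The composition of $\pi$ with the projection to $\hG/N\rho(\Lambda)$ is $\gamma$-invariant, hence constant. So $\pi$ takes its values in a single nilmanifold, on which $\gamma$ acts by a translation.

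This translation is distal \cite{AGH}: the orbits of two distinct points stay a positive distance apart. On the other hand, $\gamma\times\gamma$ is ergodic. So for almost every pair $(x,x')$, the orbit of $(\pi(x),\pi(x'))$ enters every neighborhood of the diagonal. Thus $\pi(x)=\pi(x')$ almost everywhere.

Let $\psi\rho(\Lambda)$ be the value of $\pi$. Replace $\Psi$ with $\Psi\psi^{-1}$, and $\rho$ with its conjugate by $\psi$. Then $\Psi$ takes its values in $\rho(\Lambda)$, and equivariance gives $\Gamma\subset\rho(\Lambda)$. The fibers of $\Psi$ are permuted transitively by $\Lambda$, so they all have the same measure $v$. Computing the measures of $\Sigma/\Gamma$ and $\Sigma/\Lambda$, we find
\[v\cdot[\rho(\Lambda):\Gamma]=1=\frac{v}{\#\ker\rho}.\]
So $\rho$ is an isomorphism onto $\Gamma$.

The fiber $\Sigma_1=\Psi^{-1}(1)$ is now a fundamental domain for both groups. It is preserved by the transformations $x\mapsto\rho(\lambda)\lambda x$. Under the identification $\Sigma_1\simeq\Sigma/\Lambda$, these give the action of $\Gamma$. Under $\Sigma_1\simeq\Sigma/\Gamma$, they give the action of $\Lambda$. The two actions are therefore conjugate.\qed

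\section{Exponents smaller than 1}

Let $\Gamma$ be a group with a finite symmetric generating set $S$. We consider the following condition.
\begin{itemize}
\item[(F)] There are a constant $C$ and nonempty finite sets $F_j$, for $j\ge0$, contained in the ball of radius $C2^j$ and such that $\#(sF_j\mathbin{\triangle}F_j)\le2^{-j}\,\#F_j$ for all $s\in S$.
\end{itemize}
It holds for polycyclic groups and for $(\Z/2\Z)\wr\Z$, which have controlled F\o lner pairs \cite{Tes}.

\begin{lem}\label{withZ}
Suppose that $\Gamma$ has exponential growth and satisfies {\rm(F)}. There is a coupling of $\Gamma$ and $\Z$ such that, for every $0<p<1$, every $\gamma\in\Gamma$ and every $n\in\Z$,
\[\int_X\log^p(1+|f_\omega(\gamma)|)\,d\omega<\infty,\qquad\int_Y|f'_\omega(n)|^p\,d\omega\le C_p\log^p(1+|n|).\]
\end{lem}

\begin{proof}
Give the elements of $\Gamma$ independent labels, uniform in $[0,1]$. Let $\pi_j(x)$ be the point of $xF_j$ with the smallest label. For $s\in S$ we have $\mathbf{P}(\pi_j(x)\ne\pi_j(xs))\le2^{-j}$. Write $x\sim_jy$ if $\pi_i(x)=\pi_i(y)$ for all $i\ge j$, and let $\sim_{-1}$ be equality. These equivalence relations increase with $j$. The classes of $\sim_j$ have diameter $O(2^j)$, and
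\begin{equation}\label{cut}
\mathbf{P}(x\not\sim_jxs)\le2^{1-j}.
\end{equation}
In particular, almost surely any two points are equivalent for large $j$.

Given $x\ne y$, take the largest $j$ such that $x\not\sim_jy$. Order $x$ and $y$ according to the smallest labels of their $\sim_j$-classes. This defines an equivariant linear order on $\Gamma$ in which all classes are intervals. So there are finitely many points between any two points. There is almost surely no extreme point, because the law is invariant and $\Gamma$ is infinite. Hence the order is isomorphic to that of $\Z$.

Let $\Omega$ be the set of pairs consisting of a labelling and an increasing bijection $e:\Gamma\to\Z$. Give it the law of the labelling times the counting measure. The group $\Gamma$ acts by translation, and $\Z$ acts by adding constants to $e$. The set $X=Y=\{e(1)=0\}$ is a fundamental domain for both, and $f_\omega=e$, $f'_\omega=e^{-1}$.

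Let $C_j$ be the $\sim_j$-class of $1$. It has cardinality $e^{O(2^j)}$. By (\ref{cut}), for fixed $\gamma$ the probability that $\log(1+|e(\gamma)|)>r$ is $O(1/r)$. This gives the first estimate.

For the second, we use the mass transport principle: for an equivariant random subset $R\subset\Gamma$, we have $\mathbf{P}(1\in R)=\mathbf{E}[\#(R\cap C_j)/\#C_j]$. Apply it first to the union of the inner boundaries of the $\sim_j$-classes. In a group of exponential growth, the inner boundary of a finite set $F$ has at least $c\,\#F/\log(1+\#F)$ points \cite{CSC}. With (\ref{cut}), this gives
\[\mathbf{E}\Big[\frac1{\log(1+\#C_j)}\Big]=O(2^{-j}).\]
Apply it next to the set of those $x$ for which $e^{-1}(e(x)+n)\not\sim_jx$. We get
\[\mathbf{P}(e^{-1}(n)\notin C_j)=\mathbf{E}\Big[\min\Big(1,\frac{|n|}{\#C_j}\Big)\Big]\le\mathbf{E}\Big[\frac{\log(1+|n|)}{\log(1+\#C_j)}\Big].\]
So the probability that $|e^{-1}(n)|>r$ is $O(\log(1+|n|)/r)$, uniformly in $n$. This gives the second estimate.
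\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Apply Lemma \ref{withZ} to each of the two groups, and compose the couplings over $\Z$ as in \S\ref{sec:comp}. The maps of the composition have the form $f'_{\omega_2}\circ f_{\omega_1}$, with $\omega_1$ and $\omega_2$ independent. Integrate first over $\omega_2$, using the second estimate, and then over $\omega_1$, using the first. This shows that the $p$-th moment is finite. The other direction is symmetric.
\end{proof}

\end{document}
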